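\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The singular set of harmonic maps into buildings]{Rectifiability and measure of the singular set of harmonic maps into Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set of a harmonic map from an $n$-dimensional Riemannian domain into an arbitrary Euclidean building is countably $(n-2)$-rectifiable, and that the points of order greater than one satisfy a codimension 2 Minkowski bound. We then show that the whole singular set can have locally infinite $\cH^{n-2}$-measure, even for the Bruhat--Tits building of $\mathrm{SL}_3(\mathbb Q_p)$. For $n\ge4$, local finiteness holds for all harmonic maps into all buildings of type $W$ exactly when $W$ is abelian.
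\end{abstract}

\maketitle

\section{Introduction}

Gromov and Schoen \cite{GS} based their proof of $p$-adic superrigidity in rank 1 on a regularity theorem: a harmonic map into a locally finite Euclidean building has a singular set of Hausdorff codimension at least 2. Sun \cite{Su} obtained the same bound for $\R$-trees. Breiner, Dees and Mese \cite[Theorem 1.1]{BDM} obtained it for all Euclidean buildings and all smooth Riemannian domains. Here the \emph{singular set} $\cS(u)$ consists of the points having no neighborhood that $u$ maps into one apartment.

More is known when the target is locally finite. Dees \cite{D} proved rectifiability and Minkowski-type estimates for maps from Euclidean domains into $F$-connected complexes. Breiner and Dees \cite{BD} proved rectifiability of the singular strata, and Stoner and Sun \cite{SS} extended this to locally finite DM-complexes. These arguments use the fact that the target is locally a cone, which fails for a general building. Our first theorem holds in the full generality of \cite{BDM}. Write $\cS_0(u)=\{p:\Ord^u(p)>1\}$.

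\begin{theorem}\label{A}
Let $u:(\Omega,g)\to X$ be a nonconstant harmonic map from a connected smooth Riemannian domain of dimension $n\geq2$ into a Euclidean building, not necessarily locally finite. Then $\cS(u)$ and $\cS_0(u)$ are countably $(n-2)$-rectifiable. Moreover, for each compact $K\subset\Omega$ there is a constant $C$ such that
\[
\operatorname{vol}\{x:\dist(x,\cS_0(u)\cap K)<r\}\le Cr^2\qquad\text{for all small } r>0.
\]
\end{theorem}

In particular $\cS(u)$ has $\sigma$-finite $\cH^{n-2}$-measure. The natural next statement would be that this measure is locally finite. Our second theorem shows that this is false, already for targets considered by Gromov and Schoen.

\begin{theorem}\label{B}
Let $n\ge4$. Let $X$ be either the Bruhat--Tits building of $\mathrm{SL}_3(\mathbb Q_p)$ with $p\ge7$, or the Euclidean cone over a thick generalized $m$-gon, $m\ge3$, in which some vertex has at least eight neighbors. There are a smooth metric $g$ on a neighborhood $\Omega$ of $0\in\R^n$, Euclidean to infinite order at $0$, and a harmonic map $u:(\Omega,g)\to X$ such that
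\[
\cH^{n-2}(\cS(u)\cap B_r(0))=\infty\qquad\text{for every } r>0.
\]
\end{theorem}

Together the two theorems determine when local finiteness holds.

\begin{corollary}\label{C}
Let $n\ge4$ and let $W$ be a finite reflection group. The following are equivalent.
\begin{enumerate}
\item Every harmonic map from a smooth $n$-dimensional Riemannian domain into a Euclidean building of type $W$ has a singular set of locally finite $\cH^{n-2}$-measure.
\item $W$ is abelian.
\end{enumerate}
\end{corollary}

The implication (2)$\Rightarrow$(1) holds in every dimension. We do not decide whether the converse holds for $n=3$. The metric in Theorem~\ref{B} is smooth but not real analytic. The theorem therefore has no bearing on measure bounds over flat domains, such as the local finiteness stated in the arXiv abstract of \cite{D}.

\subsection{Main ideas}
For Theorem~\ref{A} we use the frequency of the multivalued form $du$ in place of the order of $u$. Distances in the target then disappear from the argument, and no cone point is needed. Frequency functions of this kind were used for $\mathbb Z/2$-harmonic forms by Taubes \cite{Ta} and Zhang \cite{Z}. On flat domains, Stanbury \cite{St} showed that the derivative of a $Q$-valued $C^1$ harmonic function is Dirichlet minimizing and deduced rectifiability of its branch set. Our covering argument is that of Naber and Valtorta \cite{NV}, in the form developed by De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV}. We obtain the estimates it requires from one pointwise fact: the Hessian of $u$ is symmetric and trace free.

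For Theorem~\ref{B} we use singular points of order 1. We start with a harmonic function $w$ on $\R^3$ that vanishes on a plane and has dipoles accumulating at the origin. It oscillates like $\Re e^{-i/z}$, so its critical set in the plane has infinite length. We remove each dipole by writing $w=v+h$, where $h$ is a smooth solution and $v$ comes from a harmonic map into a tree. Near the former pole, $v$ solves a thin obstacle problem. The pair $(v,h)$ is then placed in the building so that $\{w=0\}$ is mapped to a wall, and the critical curves of $w$ become singular.

The small branched pieces play the role of the $\mathbb Z/2$-harmonic functions with compact branch set found by Yan \cite{Y}. Inserting such pieces and correcting the metric is an idea used for a single $\mathbb Z/2$-harmonic form in \cite{CHY} and \cite{CH}. Here one metric has to serve two functions, their sum is prescribed exactly, and the result has to define a map into a building.

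\subsection{Organization of this paper}
Section~\ref{sec:prelim} lists the results we quote. Section~\ref{sec:freq} proves the estimates behind Theorem~\ref{A}. Section~\ref{sec:osc} constructs the oscillating function, and Section~\ref{sec:model} removes one of its poles. Section~\ref{sec:proofs} proves the main theorems. Sections~\ref{sec:osc} and~\ref{sec:model} are independent of Section~\ref{sec:freq}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Harmonic maps into Euclidean buildings}
Buildings are understood as in \cite{KL}, with the maximal atlas, and $W$ denotes the finite reflection group. Harmonic means locally energy minimizing. For CAT(0) targets, the Dirichlet problem has a unique solution, harmonic maps satisfy interior Lipschitz estimates, and $d^2(u_0,u_1)$ is weakly subharmonic for harmonic $u_0,u_1$ \cite[Section 2]{KS}. A nonconstant harmonic map on a connected domain is nonconstant on every ball, by the monotonicity of the order \cite{GS}.

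\begin{theorem}[{\cite[Theorems 1.1, 6.6 and Corollary 7.3]{BDM}}; see \cite{Su} for trees]\label{bdm}
Let $u$ be as in Theorem~\ref{A}.
\begin{enumerate}
\item[(a)] $\cS(u)$ is closed and has Hausdorff dimension at most $n-2$.
\item[(b)] There is $\epsilon=\epsilon(n,g,W)>0$ such that $\Ord^u\ge1+\epsilon$ on $\cS_0(u)$.
\item[(c)] Near a point of order 1, $u=(u_1,u_2)$ maps into a subbuilding $\R^k\times Y$ with $k\geq 1$ and $\dim Y=\dim X-k$, and $u_1,u_2$ are harmonic.
\item[(d)] On each compact subdomain there are Lipschitz functions $0\le\psi_i\le1$ that vanish near $\cS(u)$, tend to 1 off $\cS(u)$, and satisfy $\int|\nabla du||\nabla\psi_i|\to0$.
\end{enumerate}
\end{theorem}

\subsection{Reifenberg theorems}
For a measure $\mu$ on $\R^n$, $n\geq3$, put
\[
\beta_\mu(x,r)^2=\inf_V r^{-n}\int_{B_r(x)}\dist(y,V)^2\,d\mu(y),
\]
where $V$ ranges over affine $(n-2)$-planes.

\begin{theorem}\label{reif}
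\emph{(a)} \cite[Theorem 3.4]{NV} There are $\delta_n,D_n>0$ with the following property. Let $B_{r_i}(a_i)$ be disjoint balls with $a_i\in B_t(x)$ and $r_i\le t$, and let $\mu=\sum r_i^{n-2}\delta_{a_i}$. Suppose that
\[
\int_{B_\ell(y)}\int_0^\ell\beta_\mu(a,t')^2\,\frac{dt'}{t'}\,d\mu(a)\le\delta_n\ell^{n-2}\qquad\text{for all $y$ and all }\ell\le2t.
\]
Then $\mu(\R^n)\le D_nt^{n-2}$.

\emph{(b)} \cite[Corollary 1.3]{AT} Let $Z$ be a Borel set such that $\mu=\cH^{n-2}|_Z$ is finite. If $\int_0^1\beta_\mu(x,r)^2\,dr/r<\infty$ for $\mu$-a.e.\ $x$, then $Z$ is countably $(n-2)$-rectifiable.
\end{theorem}

\subsection{Removable sets}
\begin{lemma}\label{remove}
Let $u$ be a Lipschitz map into a complete CAT(0) space that is harmonic outside a closed set $E$ with $\cH^{n-1}(E)=0$. Then $u$ is harmonic.
\end{lemma}
\begin{proof}
Let $u'$ be the minimizer on a small ball with the boundary values of $u$. Then $d^2(u,u')$ is locally Lipschitz, and it is subharmonic off $E$. Since $\cH^{n-1}(E)=0$, there are cutoff functions that vanish near $E$ and tend to 1 in $W^{1,1}_{loc}$. Hence $d^2(u,u')$ is subharmonic on the whole ball. Its trace is zero, so $u=u'$.
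\end{proof}

\section{The frequency of the differential}\label{sec:freq}

Let $u$ be as in Theorem~\ref{A}. We work in a small chart in which $g$ is close to the Euclidean metric. Centers of balls range over a fixed compact coordinate ball, and $Z$ is the part of $\cS_0(u)$ in that ball. Constants $c,C>0$ may depend on $u$ and the chart, but not on points or scales.

\subsection{Monotonicity}
Near a regular point, $\omega=du$ is a harmonic 1-form with values in $\R^N$, $N=\dim X$. It is defined up to a constant orthogonal transformation of $\R^N$, and it is locally bounded. Each component of $\nabla\omega$ is a trace-free symmetric matrix $A$, and such a matrix satisfies $|Ae|^2\le\frac{n-1}n|A|^2$ for unit vectors $e$. Therefore
\begin{equation}\label{alg}
\sum_{j=1}^{n-1}|\nabla_{e_j}\omega|^2\ge\frac1n|\nabla\omega|^2\qquad\text{for all orthonormal }e_1,\dots,e_{n-1}.
\end{equation}
In particular, the second singular value of $e\mapsto\nabla_e\omega$ is at least $|\nabla\omega|/n$.

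The tensors $\mathfrak p_{ij}=\langle\omega_i,\omega_j\rangle$ and $\mathfrak q_{ij}=\langle\nabla_i\omega,\nabla_j\omega\rangle$ are single valued. On the regular set, the symmetry of $\nabla\omega$ and the harmonic map equation give
\begin{equation}\label{boch}
\Delta\mathfrak p=2\mathfrak q+\mathrm{Ric}*\mathfrak p,\qquad \operatorname{div}\big(\mathfrak p-\tfrac12(\operatorname{tr}\mathfrak p)g\big)=0 .
\end{equation}
Test the trace of the first identity with $\varphi^2\psi_i$, where $\varphi$ is a cutoff function and $\psi_i$ comes from Theorem~\ref{bdm}(d). This shows $|\nabla\omega|\in L^2_{loc}$. Then $\mathfrak p\in W^{1,2}_{loc}$ by Theorem~\ref{bdm}(a), and a second use of the $\psi_i$ shows that \eqref{boch} holds weakly on $\Omega$.

Put $T=2\mathfrak q-|\nabla\omega|^2g$. By \eqref{boch}, $T=\Delta(\mathfrak p-\frac12(\operatorname{tr}\mathfrak p)g)+\mathrm{Ric}*\mathfrak p$. Commuting $\operatorname{div}$ with $\Delta$, we find that the distribution $\operatorname{div}T$ is a function, with
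\begin{equation}\label{divT}
|\operatorname{div}T|\le C(|\omega||\nabla\omega|+|\omega|^2).
\end{equation}

Using geodesic balls about $x$ of radius $r\le r_0$, with $r_0$ small, define
\[
H=\int_{\partial B_r}|\omega|^2,\quad D=\int_{B_r}|\nabla\omega|^2,\quad I=\int_{\partial B_r}\langle\nabla_r\omega,\omega\rangle,\quad \nu=\frac{rI}H,\quad \bar H=r^{1-n}H .
\]
Since $\Delta|\omega|^2\ge-C|\omega|^2$, we have $\bar H(x,t)\le2\bar H(x,r)$ for $t\le r$. Hence $H>0$ and $\int_{B_r}|\omega|^2\le CrH$. The trace of \eqref{boch} gives $I=D+\int_{B_r}\mathrm{Ric}(\omega,\omega)$. Testing \eqref{divT} with radial vector fields, we obtain for a.e.\ $r$
\begin{gather*}
H'=\tfrac{n-1}rH+2I+O(rH),\qquad I=D+O(rH),\qquad I'=D'+O(H),\\
rD'=(n-2)D+2r\int_{\partial B_r}|\nabla_r\omega|^2+O(r^2D+rH).
\end{gather*}
It follows that $\nu\ge-Cr^2$ and
\[
\nu'=\frac2{rH}\int_{\partial B_r}|r\nabla_r\omega-\nu\omega|^2+O(r(1+|\nu|)).
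\]
For a large constant $C_0$, the function $\Phi(x,r)=e^{C_0r^2}(\nu+2)-2$ therefore satisfies
\begin{equation}\label{mono}
\Phi'\ge2r+\frac2{rH}\int_{\partial B_r}|r\nabla_r\omega-\nu\omega|^2 .
\end{equation}
As $H(x,r_0)\ge c$, we have $\Phi\le\Lambda$ for some constant $\Lambda$. Consequently $|\Phi-\nu|\le Cr^2$.

We have $(\log\bar H)'=2\nu/r+O(r)$, so $\bar H(x,t)\ge c(t/r)^{2\Lambda}\bar H(x,r)$ for $t\le r$. Put $r_1=r_0/1000$. For $r\le r_1$, this doubling property and the mean value inequality give
\begin{equation}\label{doub}
\sup_{B_{200r}(x)}|\omega|^2+r^{2-n}\int_{B_{200r}(x)}|\nabla\omega|^2\le C\bar H(x,r).
\end{equation}
In particular, $\bar H(x,r)$ and $\bar H(x',r)$ are comparable when $|x-x'|\le10r$.

If $x\in Z$, then Theorem~\ref{bdm}(b) and the monotonicity of the order give $\int_{B_r(x)}|\omega|^2=O(r^{n+2\epsilon})$. Comparing with the formula for $(\log\bar H)'$, we get
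\begin{equation}\label{gap}
\Phi(x,r)\ge\epsilon\qquad\text{for }x\in Z,\ 0<r\le r_0.
\end{equation}

Finally, use the chart to define $R_{x,\alpha}(y)=\nabla_{y-x}\omega(y)-\alpha\omega(y)$. Suppose that $r'\le r/2$, and that $\Phi(x,r)-\Phi(x,r')$ and $|\alpha-\Phi(x,r)|$ are both at most $\delta\le\Lambda+1$. Integrating \eqref{mono} gives
\begin{equation}\label{pinch}
\int_{B_r(x)\setminus B_{r'}(x)}|R_{x,\alpha}|^2\le C\delta r^n\bar H(x,r).
\end{equation}
The errors from $\Phi-\nu$ and from replacing the geodesic radial field by $y-x$ are absorbed, because \eqref{mono} forces $r^2\le2\delta$.

\subsection{Consequences of pinching}
From now on, balls and planes are Euclidean ones in the chart, except in the definitions of $H$, $D$, $I$. Put $\Pi(x,r)=\Phi(x,16r)-\Phi(x,r)$.

\begin{lemma}\label{flat}
For every finite measure $\mu$ on $Z$, every $a\in Z$ and every $r\le 4r_1$,
\[
\beta_\mu(a,r)^2\le Cr^{2-n}\int_{B_r(a)}\Pi(x,r)\,d\mu(x).
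\]
\end{lemma}
\begin{proof}
Decreasing $r_1$, we may use \eqref{doub} at this scale. Rescale so that $r=1$, $\bar H(a,1)=1$, and $\mu$ is a probability measure on $B_1(a)$. Put $\kappa=\int\Pi(x,1)\,d\mu$. We may assume that $\kappa$ is small, since $\beta_\mu(a,1)\le1$. Write $R_x=R_{x,\Phi(x,1)}$.

By \eqref{doub} and the almost monotonicity of $\bar H$, we have $|\omega|\ge c$ on a subset of $B_8(a)\setminus B_4(a)$ of measure at least $c$. By \eqref{pinch} and Chebyshev's inequality, there is a set $\mathcal G\subset B_8(a)\setminus B_4(a)$ of regular points, of measure at least $c$, such that
\[
|\omega(y)|\ge c,\qquad\int|R_x(y)|^2\,d\mu(x)\le C\kappa\qquad(y\in\mathcal G).
\]
Since $\kappa$ is small, \eqref{gap} gives $|\nabla\omega|\ge c$ on $\mathcal G$.

Fix $y\in\mathcal G$ and compose $e\mapsto\nabla_e\omega(y)$ with the projection onto $\omega(y)^\perp$. By the bound on the second singular value, the composition has norm at least $c$. Its value at $y-x$ is the projection of $R_x(y)$. Hence there is a hyperplane $E_y$ through $y$ with $\dist(x,E_y)\le C|R_x(y)|$ for all $x$. Thus $\int\dist(x,E_y)^2d\mu\le C\kappa$.

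Choose $y_1\in\mathcal G$. Because $\mathcal G$ has measure at least $c$, we can choose $y_2\in\mathcal G$ with $\dist(y_2,E_{y_1})\ge c$. Both hyperplanes pass within $C\sqrt\kappa$ of a common point of $B_1(a)$, so they meet at an angle at least $c$. Therefore $\int\dist(x,E_{y_1}\cap E_{y_2})^2d\mu\le C\kappa$.
\end{proof}

Call points $x_0,\dots,x_{n-2}$ \emph{$\lambda$-independent} if each has distance at least $\lambda$ from the affine span of its predecessors.

\begin{lemma}\label{spine}
For $\eta,\theta>0$ there is $\delta>0$ with the following property. Let $z\in Z$, $r\le r_1$ and $U\le\Lambda$. Let $x_0,\dots,x_{n-2}\in Z\cap B_{5r}(z)$ be $\theta r$-independent, with affine span $V$, and suppose that
\[
U-\delta\le\Phi(x_j,\delta r)\le\Phi(x_j,100r)\le U\qquad\text{for all } j.
\]
Then $\dist(z,V)<\eta r$ and $\Phi(z,r)>U-\eta$.
\end{lemma}
\begin{proof}
Rescale so that $r=1$ and $\bar H(z,1)=1$. Norms are taken in $L^2(B_2(z))$, and $o(1)$ refers to $\delta\to0$. By \eqref{mono}, the rescaled metric is flat up to an error $o(1)$.

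We have $\|R_{x_j,U}\|=o(1)$. This follows from \eqref{pinch} outside the ball of radius $\delta$ about $x_j$, and from \eqref{doub} inside it. The map $x\mapsto R_{x,U}$ is affine. Hence $\|R_{z',U}\|=o(1)$ for the point $z'\in V$ nearest to $z$, and $\|\nabla_{e_j}\omega\|=o(1)$ for an orthonormal basis $e_1,\dots,e_{n-2}$ parallel to $V$.

Suppose that $d=|z-z'|\ge d_0$ for a fixed $d_0\in(0,1)$, and let $t\le d_0/10$. For $y\in B_{2t}(z)$, apply \eqref{alg} to the hyperplane spanned by the $e_j$ and $y-z'$. This gives
\[
|\nabla\omega|\le C\sum_j|\nabla_{e_j}\omega|+Cd_0^{-1}(|R_{z',U}|+|\omega|).
\]
For fixed $t$ we have $\bar H(z,t)\ge ct^{2\Lambda}$, so integration yields $\Phi(z,t)\le C(t/d_0)^2+o(1)$. If $t/d_0$ is small, this contradicts \eqref{gap}.

Thus $d=o(1)$, and $\|R_{z,U}\|\le\|R_{z',U}\|+Cd\|\nabla\omega\|=o(1)$. Pairing $R_{z,U}$ with $\omega$ gives $\int_{1/2}^1(\nu(z,t)-U)H(z,t)\,dt=o(1)$. By monotonicity, $\Phi(z,1)\ge U-o(1)$.
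\end{proof}

If $n=2$, then every $x_0\in Z$ is isolated in $Z$. Otherwise we could apply Lemma~\ref{spine} with $z\to x_0$, $r=|z-x_0|$ and $U=\Phi(x_0,100r)$. In the rest of this section $n\ge3$.

\subsection{Covering}
\begin{lemma}\label{pack}
There are $\eta>0$ and $C_1=C_1(n)$ with the following property. Let $B_{r_i}(a_i)$ be finitely many disjoint balls with $r_i\le r\le r_1$, whose centers form a subset of $Z$ of diameter at most $r$. If $\Phi(a_i,100r)-\Phi(a_i,r_i)\le\eta$ for all $i$, then $\sum r_i^{n-2}\le C_1r^{n-2}$.
\end{lemma}
\begin{proof}
Let $\mu_t=\sum_{r_i\le t}r_i^{n-2}\delta_{a_i}$. We show that $\mu_t(B_t(x))\le D_nt^{n-2}$ for all $x$ and all $t\le2r$. This is trivial for $t<\min r_i$. Assume it at all scales up to $t/2$. Covering by smaller balls, and using disjointness for the large radii, we get
\[
\mu_{t'}(B_{2t'}(y))\le C(n)\,t'^{\,n-2}\qquad\text{for all $y$ and all } t'\le2t.
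\]
Let $\mu$ be the restriction of $\mu_t$ to $B_t(x)$. If $t'\le r_i$, then $\beta_\mu(a_i,t')=0$. If $t'>r_i$, then every $a_j\in B_{t'}(a_i)$ has $r_j<t'$. By Lemma~\ref{flat} and Fubini's theorem, for $\ell\le2t$,
\[
\int_{B_\ell(y)}\int_0^\ell\beta_\mu^2\,\frac{dt'}{t'}\,d\mu
\le C\int_{B_{2\ell}(y)}\int_{r_j}^\ell\Pi(a_j,t')\,\frac{dt'}{t'}\,d\mu_\ell(a_j)\le C\eta\,\ell^{n-2}.
\]
For small $\eta$, Theorem~\ref{reif}(a) completes the induction.
\end{proof}

\begin{proposition}\label{cover}
For $s\le r\le r_1$, every subset of $Z$ of diameter at most $r$ can be covered by $C(r/s)^{n-2}$ balls of radius $s$.
\end{proposition}
\begin{proof}
Fix $s$, and let $\mathcal N(A)$ be the least number of balls of radius $s$ that cover $A$. Let $\mathcal P(U)$ be the supremum of $(s/r)^{n-2}\mathcal N(A)$ over all $r\in[s,r_1]$ and all $A\subset Z$ with $\operatorname{diam}A\le r$ and $\Phi(\cdot,100r)\le U$ on $A$. This number is finite, and it vanishes for $U<\epsilon$. We must bound $\mathcal P(\Lambda)$ independently of $s$.

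Take $\eta$ from Lemma~\ref{pack}, a small $\theta$ to be chosen, and $\delta$ from Lemma~\ref{spine}. For $A$, $r$, $U$ as above and $a\in A$, put
\[
r_a=\sup\big(\{s\}\cup\{t\in[s,r]:\Phi(a,t)<U-\eta\}\big).
\]
Choose disjoint balls $B_{r_i}(a_i)$, $r_i=r_{a_i}$, such that the balls $B_{5r_i}(a_i)$ cover $A$. At most $C(n)$ of them have $r_i=r$, and Lemma~\ref{pack} applies to the others. So $\sum r_i^{n-2}\le C(n)r^{n-2}$.

Let $A_i=A\cap B_{5r_i}(a_i)$. If $r_i=s$, then $\mathcal N(A_i)\le C(n)$. Otherwise $\Phi(a_i,r_i)\le U-\eta$. By Lemma~\ref{spine}, the set
\[
F_i=\{a\in A_i:\Phi(a,\delta r_i)>U-\delta\}
\]
then contains no $n-1$ points that are $\theta r_i$-independent. So $F_i$ lies within $\theta r_i$ of an $(n-3)$-plane, and it splits into $C(n)\theta^{3-n}$ sets of diameter at most $\theta r_i$. The set $A_i\setminus F_i$ splits into $C(n,\delta)$ sets of diameter at most $\delta r_i/100$, on which $\Phi(\cdot,\delta r_i)\le U-\delta$. A piece of diameter less than $s$ needs only one ball. Summing over $i$ gives
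\[
\mathcal P(U)\le C(n)\,\theta\,\mathcal P(U)+C(n,\theta,\delta)\big(1+\mathcal P(U-\delta)\big).
\]
Choose $\theta$ so that $C(n)\theta\le\frac12$, and iterate at most $1+\Lambda/\delta$ times.
\end{proof}

\section{An oscillating harmonic function}\label{sec:osc}

Write $\bx=(x,y,t)\in\R^3$, $\rho=(x^2+y^2)^{1/2}$ and $e=(0,0,1)$. Let
\[
\mathcal T=(\mathbb Z+\tfrac12)\cup\{\pm k^2:k=1,2,\dots\},\qquad p_\tau=e/\tau\quad(\tau\in\mathcal T).
\]

\begin{proposition}\label{osc}
There are nonzero real numbers $c_\tau=O(e^{-\pi\sqrt{|\tau|}})$ such that the function $f(\bx)=\sum_{\tau\in\mathcal T}c_\tau|\bx-p_\tau|^{-3}$ has the following properties.
\begin{enumerate}
\item[(a)] For large $|\tau|$, we have $\big|f-c_\tau|\bx-p_\tau|^{-3}\big|\le C|\tau|^7|c_\tau|$ on $B_{c\tau^{-2}}(p_\tau)$.
\item[(b)] For every $r>0$, the zero set of $f$ in $\{(x,0,t):|t|\le x<r\}$ has infinite $\cH^1$-measure.
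\end{enumerate}
\end{proposition}

The function $yf$ is a sum of dipoles, so it is harmonic away from $0$ and the points $p_\tau$. Also $f$ depends only on $(\rho,t)$ and solves $f_{\rho\rho}+3f_\rho/\rho+f_{tt}=0$. By the maximum principle, $f$ takes both signs near each of its zeros with $\rho>0$.

\begin{proof}
Consider
\[
G(z)=\frac z{\cos(\pi z)\,\sin(\pi\sqrt z)\,\sinh(\pi\sqrt z)} .
\]
This function is even, meromorphic, and real on the real axis. Its poles are simple and form the set $\mathcal T$, whose points are at least $\frac12$ apart. Let $\gamma_\tau$ be the residues, and put $M_\tau=|\tau|^{3/2}e^{-\pi\sqrt{|\tau|}}$. Suppose that $\Re z\ge0$, $|z|\ge1$ and $\dist(z,\mathcal T)\ge\frac18$. Then $|\sin\pi\sqrt z|\ge c|z|^{-1/2}$ and $\Re\sqrt z\ge\sqrt{\Re z}$, so
\begin{equation}\label{Gbound}
|G(z)|\le C|z|^{3/2}e^{-\pi|\Im z|-\pi\sqrt{\Re z}} .
\end{equation}
Direct computation gives $c|\tau|^{-1/2}M_\tau\le|\gamma_\tau|\le CM_\tau$. By \eqref{Gbound}, $G(z)=\sum\gamma_\tau/(z-\tau)$.

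We use the elementary identity
\[
(\rho^2+t^2)^{-1/2}=-\frac2\pi\int_0^\infty\Im\frac1{t+i\rho\cosh\xi}\,d\xi .
\]
It shows that
\begin{gather}
V:=\sum\frac{\gamma_\tau}{|\bx-\tau e|}=-\frac2\pi\int_0^\infty\Im G(t+i\rho\cosh\xi)\,d\xi,\label{Vrep}\\
F:=\sum\frac{\gamma_\tau}{|\bx-\tau e|^3}=-\frac{V_\rho}\rho=\frac2{\pi\rho}\int_0^\infty\Re G'(t+i\rho\cosh\xi)\cosh\xi\,d\xi .\label{Frep}
\end{gather}
Put $c_\tau=\gamma_\tau|\tau|^{-3}$. Then $f(\bx)=|\bx|^{-3}F(\bx/|\bx|^2)$.

(a) The function $G_\tau=G-\gamma_\tau/(z-\tau)$ is holomorphic on the strip $|\Re z-\tau|\le\frac38$ and real on the real axis. By \eqref{Gbound} and the maximum principle, $|G_\tau|\le CM_\tau/(1+|\Im z|)$ there. Hence
\[
|\Im G_\tau(t+i\sigma)|\le CM_\tau\min(\sigma,1/\sigma)\qquad\text{for }|t-\tau|\le\tfrac14,\ \sigma>0 .
\]
By \eqref{Vrep}, the harmonic function $V-\gamma_\tau|\bx-\tau e|^{-1}$ is bounded by $CM_\tau$ on $B_{1/4}(\tau e)$. It is axially symmetric, so interior estimates for its Hessian give
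\[
\big|F-\gamma_\tau|\bx-\tau e|^{-3}\big|\le CM_\tau\qquad\text{on }B_{1/8}(\tau e).
\]
Inversion gives (a), since $|\tau|^3M_\tau\le C|\tau|^{13/2}|c_\tau|$.

(b) As $z\to\infty$ in the sector $\Im z\ge|\Re z|$,
\[
\frac{G'}G=\frac1z+\pi\tan\pi z-\frac\pi{2\sqrt z}\big(\cot\pi\sqrt z+\coth\pi\sqrt z\big)\longrightarrow i\pi .
\]
Let $\rho\to\infty$ with $|t|\le\rho$. Then, uniformly in $\xi\geq 0$,
\[
G'(t+i\rho\cosh\xi)=(i\pi+o(1))\,G(t+i\rho)\,e^{-(\pi+o(1))\rho(\cosh\xi-1)} .
\]
Substitute $\xi=\rho^{-1/2}\xi'$ in \eqref{Frep} and use dominated convergence. We obtain
\[
F(\rho,t)=-\sqrt2\,\rho^{-3/2}\big(\Im G(t+i\rho)+o(|G(t+i\rho)|)\big).
\]
Moreover $\partial_t\arg G(t+i\rho)\to\pi$. So for large $\rho$, the function $F(\rho,\cdot)$ changes sign on every subinterval of $[-\rho,\rho]$ of length 3, and it has at least $\rho/4$ zeros in $[-\rho,\rho]$.

By the coarea inequality, the zero set of $F$ in $\{y=0,\ R\le x<2R,\ |t|\le x\}$ has length at least $cR^2$ for large $R$. Its image under inversion has length at least $c$. Summing over $R=2^k$ proves (b).
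\end{proof}

\section{Replacing a pole by a branched map}\label{sec:model}

Call a function on $\R^3$ \emph{symmetric} if it is even in $x$ and odd in $y$. Put $\zeta=y+ix$, $v_0=\Re\zeta^{11}$, and
\[
P_a(\zeta)=\zeta(\zeta^2-a^2)^2(\zeta^2-4a^2)(\zeta^2-9a^2)^2=\sum_{j=0}^5k_j\,a^{2j}\zeta^{11-2j}.
\]
For $a>0$ we have $P_a\ge0$ near the double root $3a$, and $P_a\le0$ near the double root $a$. We use the first root for positive dipoles and the second for negative ones. Fix a smooth even function $0\le\chi\le1$ that equals 1 on $[-1,1]$ and vanishes outside $(-2,2)$.

Consider a sequence of triples $(s,\kappa,R)$ with $s\downarrow0$. We write $O(s^\infty)$ for a quantity that is $O(s^k)$ for every $k$ along the sequence. Assume that $0\ne\kappa=O(s^\infty)$, that $yR$ is symmetric and harmonic on $B_8$, and that $R\to0$ in $C^\infty(\overline B_7)$. Put
\[
\sigma=\operatorname{sign}\kappa,\quad y_0=(2+\sigma)s,\quad p=(0,y_0,0),\quad a=s\chi(t),\quad\varrho=(\rho^2+a^2)^{1/2}.
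\]
The \emph{cores} are the ball $B_{s^2/2}(p)$ and its mirror image in $\{y=0\}$.

\begin{proposition}\label{model}
For small $s$ there are symmetric, uniformly Lipschitz functions $v,w$ on $B_7$ and an operator $L=\Delta+A^{ij}\partial_i\partial_j+b^j\partial_j$ with the following properties. The coefficients $A,b$ are smooth and are $O(s)$ in every $C^k$.
\begin{enumerate}
\item Outside $B_6$, we have $L=\Delta$, $v=v_0$ and $w=\kappa y(|\bx|^{-3}+R)$.
\item The function $h=w-v$ is smooth and $Lh=0$. The function $v$ is smooth with $Lv=0$ outside a compact subset of $\{x=0\}$ contained in the cores.
\item In the cores $L=\Delta$. Map $B_{s^2/2}(p)$ into a tripod, at distance $|v|$ from the vertex, by sending the sets $\{\sigma v>0\}$, $\{\sigma v<0,\,x>0\}$ and $\{\sigma v<0,\,x<0\}$ to the three legs. This map is energy minimizing.
\item $|v-\Re P_a(\zeta)|\le Cs\varrho^{11}$, and $(y-2a)\,v(0,y,t)\ge0$ for $y\ge0$.
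\end{enumerate}
\end{proposition}

\begin{proof}
We work in three disjoint shells, from the outside inward.

\emph{Step 1: splitting the dipole.} Let $\bar p=-p$ and $q=\kappa/(2y_0)$. Put
\[
w^0=\kappa y(|\bx|^{-3}+R),\qquad w^1=q\big(|\bx-p|^{-1}-|\bx-\bar p|^{-1}\big)+\kappa yR .
\]
On $\frac12\le|\bx|\le7$, the quotient $(w^1-w^0)/(\kappa y)$ is $O(s^2)$ in every $C^k$. Use a radial cutoff to define $w^2$, equal to $w^1$ on $B_5$ and to $w^0$ outside $B_6$.

The function $Q=w^2/(\kappa y)$ converges smoothly to $|\bx|^{-3}$ on $\frac12\le|\bx|\le7$. The first two $t$-derivatives of $|\bx|^{-3}$ have no common zero. Hence
\[
T=\frac{Q_t\partial_t+Q_{tt}\partial_t^2}{Q_t^2+Q_{tt}^2}
\]
has coefficients bounded in every $C^k$, and $Tw^2=\kappa y$. On $B_7\setminus B_4$ set
\[
L=\Delta-\frac{\Delta w^2}{\kappa y}\,T .
\]
Then $Lw^2=0$. Also $Lv_0=0$, because $v_0$ is harmonic and independent of $t$. The coefficients of $L-\Delta$ are $O(s^2)$ and are supported in $\overline B_6\setminus B_5$.

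\emph{Step 2: unfolding $v_0$.} For $1\le j\le5$ we choose a smooth symmetric function $E_j$, independent of $s$, such that
\begin{itemize}
\item $E_j$ is supported in $[-2,2]^3$ and equals $\Re\zeta^{11-2j}$ on $[-1,1]^3$;
\item $E_j(0,y,t)=\chi(t)^{2j}\chi(y)y^{11-2j}$;
\item $\Delta E_j$ vanishes to infinite order on $\{x=0\}$.
\end{itemize}
The last two conditions determine the Taylor series of $E_j$ in $x$. Its coefficients agree with those of $\chi(x)\chi(t)^{2j}\chi(y)\Re\zeta^{11-2j}$ for $(y,t)$ inside $[-1,1]^2$ or outside $[-2,2]^2$. So Borel's lemma supplies the required correction. Put
\[
\Psi=v_0+\sum_{j=1}^5k_js^{2j}E_j .
\]
Then $\Psi=\Re P_s$ on $[-1,1]^3$. Also $\Psi(0,y,t)=\chi(y)P_a(y)+(1-\chi(y))y^{11}$, which has the sign required in (4).

Expand in $(x,y)$ about the $t$-axis. For $\rho\le1$ we get
\[
\Psi=\Re P_a+\sum_{1\le l\le j\le5}\partial_t^{2l}(a^{2j})\,Y_{jl}(x,y)+\sum_{j=1}^5s^{2j}\tilde E_j .
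\]
Here $Y_{jl}$ is a symmetric homogeneous polynomial of degree $11-2j+2l$, and $\tilde E_j$ is a fixed symmetric function vanishing to order 13 on the axis. For $k\geq1$ we have $|\partial_t^k(a^{2j})|\le Csa^{\max(2j-k,0)}$.

The operators $D_1=\partial_x^2$ and $D_2=x^{-1}y\,\partial_x\partial_y$ preserve smooth symmetric functions. Counting degrees in $(x,y,a)$, we obtain on $B_7$
\begin{equation}\label{weights}
|\Psi-\Re P_a|\le Cs\varrho^{11},\qquad |D_l(\Psi-\Re P_a)|+|\Psi_t|+|\Psi_{tt}|\le Cs|y|\varrho^8 .
\end{equation}
(For $\rho\ge1$ these bounds are immediate.)

The functions $y^{-1}D_1\Re P_a=-y^{-1}\Re P_a''$ and $y^{-1}D_2\Re P_a=-x^{-1}\Im P_a''$ are homogeneous polynomials of degree 8 in $(x,y,a)$. A common zero with $x\ne0$ would give a nonreal root of $P_a''$. A common zero with $x=0$ would give a multiple root of $P_a''$. By Rolle's theorem the roots of $P_a''$ are real, and they are simple if $a\ne0$. So the only common zero is the origin.

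On the shell $[-2,2]^3\setminus(-1,1)^3$, put
\[
\tilde D_l=D_l-\frac{D_lw^2}{\kappa y}\,T,\qquad g_l=y^{-1}\tilde D_l\Psi .
\]
Then $\tilde D_lw^2=0$, and the $g_l$ are bounded in every $C^k$. By \eqref{weights} and the preceding paragraph, $g_1^2+g_2^2\ge c\varrho^{16}\ge cx^{16}$ for small $s$. On this shell set
\[
L=\Delta-\frac{\Delta\Psi}y\cdot\frac{g_1\tilde D_1+g_2\tilde D_2}{g_1^2+g_2^2}.
\]
Every derivative of $\Delta\Psi/y$ is $O(s^2|x|^k)$ for every $k$. So the coefficients of $L-\Delta$ extend smoothly across $\{x=0\}$ and are $O(s^2)$ in every $C^k$. They also extend smoothly by zero outside the shell. By construction, $L\Psi=Lw^2=0$ there.

\emph{Step 3: a thin obstacle problem.} Put $r=s^2$ and $\varepsilon=|q|^{1/3}$. On the disc $\mathcal D=B_r(p)\cap\{x=0\}$, the function $\sigma P_s(y)$ is comparable to $s^9(y-y_0)^2$. For small $\lambda\ge0$ consider the harmonic polynomial
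\[
H_\lambda=\sigma\Re P_s+\varepsilon(t^2-x^2)-\lambda .
\]
Let $U_\lambda$ minimize $\int_{\R^3}|\nabla U|^2$ among all $U\in\dot H^1(\R^3)$ with $U\ge-H_\lambda$ on $\mathcal D$. Then $0\le U_\lambda\le\lambda$, and $U_\lambda=\mu_\lambda*|\bx|^{-1}$ for a nonnegative measure $\mu_\lambda$ supported in $\mathcal D\cap\{H_\lambda\le0\}$. In particular $U_\lambda$ is even in $x$. Moreover, $U_\lambda$ is the least nonnegative superharmonic function satisfying the constraint.

This last property gives, for $\lambda<\lambda'$,
\[
U_\lambda\le U_{\lambda'}\le U_\lambda+(\lambda'-\lambda)\min(1,r/|\bx-p|).
\]
So the mass of $\mu_\lambda$ is continuous in $\lambda$. It vanishes at $\lambda=0$. Since $U_\lambda\ge\lambda/2$ on a disc of radius $c\sqrt\lambda$, comparison with the capacitary potential of that disc shows that the mass is at least $c\lambda^{3/2}$.

We can therefore fix $\lambda\le C|q|^{2/3}$ such that the mass equals $|q|$. Write $H=H_\lambda$ and $U=U_\lambda$. Since $\varepsilon\le s^9$, the support of $\mu_\lambda$ lies within $C(\lambda/\varepsilon)^{1/2}\le C|q|^{1/6}=O(s^\infty)$ of $p$.

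Let $\eta$ be a standard cutoff function for $B_{r/2}(p)\subset B_r(p)$. On $B_r(p)$ define
\[
v=(1-\eta)\Re P_s+\eta\,\sigma(H+U),\qquad w=w^1+\eta\big(\sigma U-q|\bx-p|^{-1}\big).
\]
Define $v,w$ on $B_r(\bar p)$ by odd reflection, and put $v=\Psi$, $w=w^2$ elsewhere. In the core,
\[
w-v=\big(w^1-q|\bx-p|^{-1}\big)-\sigma H
\]
is harmonic. On $\mathcal D$ we have $\sigma v\ge0$, and $|v-\Psi|=O(s^\infty)$ everywhere. Together with Step 2, this proves (4).

On the shell $r/2\le|\bx-p|\le r$, both $v-\Re P_s$ and $(w-w^1)/q$ are $O(s^\infty)$ in every $C^k$. Rescale this shell to unit size. The matrices $s^{-9}\nabla^2v$ approach a nonzero multiple of $\operatorname{diag}(-1,1,0)$, which has rank 2. The matrices $r^3q^{-1}\nabla^2w$ approach the Hessian of $|\bx|^{-1}$, which has rank 3. So these two matrices are uniformly linearly independent. Let $A$ be the unique matrix in their span with
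\[
A^{ij}v_{ij}=-\Delta v,\qquad A^{ij}w_{ij}=-\Delta w .
\]
It is $O(s^\infty)$ in every $C^k$, and it extends smoothly by zero. Set $L=\Delta+A^{ij}\partial_i\partial_j$ on this shell, reflect to the mirror shell, and set $L=\Delta$ wherever $L$ has not yet been defined. This proves (1) and (2).

It remains to prove (3) and the Lipschitz bound. Since $H$ is harmonic, $\sigma v=H+U$ minimizes the Dirichlet energy on the core among functions with the same trace that are nonnegative on $\{x=0\}$. The map in (3) is in $W^{1,2}$ and has the same energy as $v$.

Let $u'$ be the minimizer into the tripod with the same trace. By uniqueness, $u'$ intertwines $x\mapsto-x$ with the exchange of the last two legs. So it maps $\{x=0\}$ into the first leg. Its distance from the vertex, counted positive on the first leg and negative on the others, is then a competitor for $\sigma v$ with the same energy as $u'$. This proves (3).

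Finally, $|v|\le Cr^2$ on the core, so the interior Lipschitz estimate bounds $\nabla v$, and hence $\nabla w$, on $B_{r/4}(p)$. Away from this ball and its mirror image, the gradient bounds follow from the formulas.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{A}}
We first treat the closed set $\cS_0(u)$. If $n=2$, it is discrete by Section~\ref{sec:freq}. Let $n\ge3$. Proposition~\ref{cover} gives the volume estimate. It also shows that $\mu=\cH^{n-2}|_Z$ is finite and satisfies $\mu(B_r(x))\le Cr^{n-2}$. By Lemma~\ref{flat} and Fubini's theorem,
\[
\int\int_0^{r_1}\beta_\mu(a,r)^2\,\frac{dr}r\,d\mu(a)\le C\int\int_0^{r_1}\Pi(x,r)\,\frac{dr}r\,d\mu(x)\le C\Lambda\,\mu(Z).
\]
So $\cS_0(u)$ is countably $(n-2)$-rectifiable by Theorem~\ref{reif}(b).

For $\cS(u)$ we use induction on $\dim X$, the case $\dim X=0$ being trivial. Near a point of order 1, Theorem~\ref{bdm}(c) gives $\cS(u)\subset\cS(u_2)$. The set $\cS(u_2)$ is empty if $u_2$ is constant, and otherwise it is countably $(n-2)$-rectifiable by induction. Countably many such neighborhoods cover $\Omega\setminus\cS_0(u)$. \qed

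\subsection{Proof of Theorem~\ref{B}}
\emph{Step 1: the functions and the metric.} Take $f$ and $c_\tau$ from Proposition~\ref{osc}, and put
\[
\ell_\tau=\tau^{-4},\qquad s_\tau=e^{-|\tau|^{1/4}},\qquad\kappa_\tau=c_\tau\ell_\tau^{-13}.
\]
As $|\tau|\to\infty$ we have $\kappa_\tau=O(s_\tau^\infty)$, and $s_\tau=O(\ell_\tau^k)$ for every $k$. For large $|\tau|$ the balls $B_{8\ell_\tau}(p_\tau)$ have disjoint projections to the $t$-axis. In the coordinates $(\bx-p_\tau)/\ell_\tau$, the pair $\ell_\tau^{-11}(v_0,yf)$ becomes
\[
\big(v_0,\ \kappa_\tau y(|\bx|^{-3}+R_\tau)\big).
\]
By Proposition~\ref{osc}(a), $R_\tau=O(|\tau|^{-5})$ on $B_8$. Since $yR_\tau$ is harmonic, $R_\tau\to0$ smoothly on $\overline B_7$.

Insert the functions and the operator of Proposition~\ref{model} in each ball, scaled back to the original size. Keep $(v_0,yf,\Delta)$ elsewhere. On a small ball $B\subset\R^3$ about $0$ we obtain symmetric functions $v$, $w$, $h=w-v$ and an operator $L=\Delta+A^{ij}\partial_i\partial_j+b^j\partial_j$. The functions are Lipschitz, because $\sum|c_\tau|\ell_\tau^{-3}<\infty$.

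The $k$-th derivatives of $A$ and $b$ in the ball about $p_\tau$ are $O(s_\tau\ell_\tau^{-k-1})$. So $A$ and $b$ are smooth on $B$ and vanish to infinite order at $0$. Put
\[
a(t)=\sum_\tau\ell_\tau s_\tau\,\chi\big((t-1/\tau)/\ell_\tau\big),\qquad\varrho=(\rho^2+a^2)^{1/2}.
\]
By Proposition~\ref{model}(4) and homogeneity,
\begin{equation}\label{signs}
|v-\Re P_a|\le\delta\varrho^{11},\qquad(y-2a)\,v(0,y,t)\ge0\quad(y\ge0),
\end{equation}
where $\delta$ is as small as we wish once $B$ is small. Outside the inserted balls the first bound follows from $|v_0-\Re P_a|\le Ca^2\varrho^9$.

Let $\Omega=B\times(-1,1)^{n-3}$, with coordinates $x^1,\dots,x^n$. Define a symmetric matrix $\Sigma$ by
\[
\Sigma^{ij}=\delta^{ij}+A^{ij},\qquad\Sigma^{4j}=\Sigma^{j4}=x^4\Big(b^j-\sum_{i\le3}\partial_iA^{ij}\Big)\qquad(i,j\le3),
\]
with the remaining entries those of the identity. This is the only place where we use $n\ge4$. For small $B$ the matrix $\Sigma$ is positive definite. For functions $\phi$ of $\bx$ alone, $\operatorname{div}(\Sigma\nabla\phi)=L\phi$.

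Define $g$ by $g^{ij}=(\det\Sigma)^{-1/(n-2)}\Sigma^{ij}$, so that $\sqrt{\det g}\,g^{ij}=\Sigma^{ij}$. Then solutions of $L\phi=0$ are $g$-harmonic. The metric is Euclidean over the cores, and Euclidean to infinite order at $0$. All maps below depend only on $\bx$.

\emph{Step 2: a map into a tree.} Let $B^+=B\cap\{y>0\}$. For $x>0$, define
\[
\Theta=\sum_r\arg(\zeta-r)\in(0,11\pi),
\]
where $r$ runs over the roots of $P_{a(t)}$ with multiplicity. This is a continuous argument of $P_a(\zeta)$. When $a>0$, its boundary values on $\{x=0\}$ are $0$, $2\pi$, $3\pi$, $5\pi$ on the $y$-intervals $(3a,\infty)$, $(2a,3a)$, $(a,2a)$, $(0,a)$ respectively.

We claim that
\begin{equation}\label{barrier}
|\Re P_a|=|P_a|\ge c\varrho^{11}\qquad\text{on }\{x>0,\ y\geq0,\ \Theta\in\{2\pi,3\pi,5\pi\}\}.
\end{equation}
This is clear if $a=0$. Otherwise scale to $a=1$. It suffices to show that these level sets stay away from the roots. They lie in $\{x^{-1}\Im P_1=0\}$. That set avoids the simple roots, and it approaches a double root only perpendicularly to the real axis. Along this approach, $\Theta\to\pi$ at the root 3 and $\Theta\to4\pi$ at the root 1. This proves \eqref{barrier}.

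Consider the open subsets
\[
O_+=\{x>0,\ \Theta<2\pi\},\qquad O_-=\{x>0,\ 3\pi<\Theta<5\pi\}
\]
of $B^+$. On $\{x=0\}$, the boundary of $O_+$ lies in $\{y\ge2a\}$ and that of $O_-$ lies in $\{y\le2a\}$. By \eqref{signs} and \eqref{barrier}, $v\ge0$ on $\partial O_+$ and $v\le0$ on $\partial O_-$.

Let $Y$ be the tree made of four rays with a common vertex. Define $\hat v:B^+\to Y$, at distance $|v|$ from the vertex, by sending
\[
\{v>0\}\setminus O_-,\qquad\{v<0\}\setminus O_+,\qquad\{v<0\}\cap O_+,\qquad\{v>0\}\cap O_-
\]
to the legs $1,2,3,4$ respectively. Each of these sets is a union of components of $\{v\ne0\}$, so $\hat v$ is Lipschitz.

The proof of \eqref{barrier} also shows that the half $\{x>0\}$ of a core in $B^+$ lies in $O_+$ if $\sigma=1$, and in $O_-$ if $\sigma=-1$. So on each such core, $\hat v$ is the minimizing map of Proposition~\ref{model}(3). Outside the cores, near a point where $(v,\nabla v)\ne0$, the map $\hat v$ takes values in a line of $Y$ and has coordinate $v$. It is harmonic there as well.

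\emph{Step 3: a map into the building.} Let $X$ be the cone, with vertex $o$, over the generalized $m$-gon $\Gamma$, whose edges have length $\pi/m$. We use three standard properties of $\Gamma$:
\begin{itemize}
\item a path with at most $m$ edges and no backtracking is a geodesic;
\item a path with $m+1$ edges and no backtracking lies in a $2m$-cycle, which is the only $2m$-cycle containing its first and last edges;
\item if two vertices are opposite, every edge at one of them begins a geodesic to the other.
\end{itemize}

Let $\mathsf n$ be a vertex with at least eight neighbors. Choose four geodesics $\gamma_1,\dots,\gamma_4$ from $\mathsf n$ to one opposite vertex, with distinct first edges. Let $C_1,C_2$ be the first two edges of $\gamma_2$. Choose a $2m$-cycle $\mathcal Z$ that contains $C_2$, $C_1$ and a fifth edge $C_1'$ at $\mathsf n$. Let $\gamma_2'=(C_1',\dots,C_m')$ follow $\mathcal Z$ for $m-1$ edges and leave $\mathcal Z$ on its last edge. This is possible because $\Gamma$ is thick. Then
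\begin{equation}\label{nocycle}
\text{no $2m$-cycle contains all of } C_2,\ C'_{m-1},\ C'_m .
\end{equation}
Join $\mathsf n$ to the endpoint of $\gamma_2'$ by geodesics $\gamma_1',\gamma_3',\gamma_4'$ that begin with three further edges at $\mathsf n$.

The cones over $\bigcup\gamma_i$ and $\bigcup\gamma_i'$ are convex copies of $Y\times\R$. Let $\iota,\iota':Y\times\R\to X$ be the corresponding isometric embeddings. They send (leg $i$)$\,\times\R$ to the cones over $\gamma_i$ and $\gamma_i'$, and the positive $\R$-axis to the ray through $\mathsf n$. With $\vartheta=\pi/m$, define
\[
u(x,y,t)=\begin{cases}\iota\big(\sin\vartheta\;\hat v(x,y,t),\ \cos\vartheta\;h(x,y,t)\big),&y>0,\\ o,&y=0,\\ \iota'\big(\sin\vartheta\;\hat v(x,-y,t),\ \cos\vartheta\;h(x,y,t)\big),&y<0.\end{cases}
\]
This map is Lipschitz. Suppose that $y>0$ and that the direction of $u(x,y,t)$ lies on $\gamma_i$ at distance $\varphi$ from $\mathsf n$. Since $h$ is odd in $y$, the direction of $u(x,-y,t)$ lies on $\gamma_i'$ at distance $\pi-\varphi$ from $\mathsf n$. These two directions are antipodal, because $\gamma_i$ and $\gamma_i'$ have different first edges.

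\emph{Step 4: $u$ is harmonic.} Let $\mathcal F$ consist of the finitely many functions
\[
\pm\sin\vartheta\cos(k\vartheta)\,v-\cos\vartheta\sin(k\vartheta)\,h,\qquad k=0,\dots,m.
\]
Each is a nontrivial combination of $v$ and $w$. None vanishes identically: on the part of $\{y=0\}$ outside the inserted balls, $v_y=-11x^{10}$, whereas $w_y=f$ changes sign. Each is a smooth solution of $L\phi=0$ on the connected open set obtained by removing $0$ and the compact sets of Proposition~\ref{model}(2). For a nontrivial solution of such an equation in three variables, the set $\{\phi=0,\ \nabla\phi=0\}$ has dimension at most 1 \cite{HS}.

Let $E$ consist of $0$ and of the points outside the cores where $\phi=0$ and $\nabla\phi=0$ for some $\phi\in\mathcal F$. This set is closed and $\cH^2(E)=0$. By Step 2, $u$ is harmonic on $\{y\ne0\}\setminus E$.

Consider a point of $\{y=0\}\setminus E$. There $\phi_y\ne0$ for all $\phi\in\mathcal F$. So $u$ maps the nearby points with $y>0$ into the cone over a single edge, and those with $y<0$ into the cone over an opposite edge. Some apartment contains both cones. By the antipodality in Step 3, $u$ is given in a chart of this apartment by $(\pm\sin\vartheta\;v,\ \cos\vartheta\;h)$ on a whole neighborhood of the point. So $u$ is harmonic there. Lemma~\ref{remove}, applied to $E\times(-1,1)^{n-3}$, shows that $u$ is harmonic on $\Omega$.

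\emph{Step 5: the singular set.} Let $\bx_0=(x,0,t)\in B$ be a zero of $f$ with $x>0$ and $|t|\le x$. Near $\bx_0$ we have $v=v_0$ and $w=yf$, and $\Theta$ is close to $11\pi/2$. At nearby points with $y>0$, we therefore have $v<0$, the map $\hat v$ takes values in leg 2, and $h=|v|+yf$. The direction of $u$ lies on $\gamma_2$ at distance $\varphi$ from $\mathsf n$, where
\[
\tan\varphi=\frac{|v|}{|v|+yf}\,\tan\vartheta .
\]
Thus it lies in the interior of $C_1$ where $f>0$, and in the interior of $C_2$ where $f<0$. At the mirror points it lies in the interior of $C_m'$ and $C'_{m-1}$, respectively.

The function $f$ takes both signs near $\bx_0$. Suppose that an apartment contained the image of a neighborhood of $\bx_0$. It would contain $o$, so it would be the cone over a $2m$-cycle containing these four edges. This contradicts \eqref{nocycle}. Hence $\{\bx_0\}\times(-1,1)^{n-3}\subset\cS(u)$. By Proposition~\ref{osc}(b), $\cS(u)$ has infinite $\cH^{n-2}$-measure in every neighborhood of $0$.

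Finally, consider the Bruhat--Tits building of $\mathrm{SL}_3(\mathbb Q_p)$. A small ball about a vertex is isometric to a ball in the cone over the incidence graph of $\mathbb P^2(\mathbb F_p)$. This graph is a generalized triangle of valence $p+1\ge8$. After shrinking $B$, the map $u$ takes values in that ball. An apartment through the vertex determines a hexagon in the link, so Step 5 applies unchanged. \qed

\subsection{Proof of Corollary~\ref{C}}
Suppose that $W$ is abelian. Then $X$ is a product of trees and a Euclidean space \cite[Section 4.3]{KL}, and $\cS(u)$ is contained in the union of the singular sets of the nonconstant tree-valued components $u_i$. By Theorem~\ref{bdm}(c), $\cS(u_i)\subset\cS_0(u_i)$. Theorem~\ref{A} now gives (1).

Suppose that $W$, acting on $\R^N$, is not abelian. Then two of its reflections generate a dihedral group of order $2m$ with $m\ge3$. Tits's free construction \cite{T} gives a generalized $m$-gon in which every vertex has infinitely many neighbors. Let $X$ be its cone. After enlarging the Weyl group \cite[Lemma 2.1]{BDM}, $X\times\R^{N-2}$ is a building of type $W$. If $u$ is the map of Theorem~\ref{B}, then $(u,0)$ is harmonic and has the same singular set as $u$. So (1) fails. \qed

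\end{document}
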